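\documentclass[10pt, a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[linktocpage]{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\ca}[1]{\mathcal{#1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheoremstyle{citing}{}{}{\itshape}{}{\bfseries}{.}{ }{\thmnote{#3}}
\theoremstyle{citing}
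\newtheorem{cit}{}
\numberwithin{equation}{section}

\title[Suslin's Problem and the Hermite ring conjecture]{Suslin's Problem and the Hermite ring conjecture in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every unimodular row of length $r+1$ over $R[t]$ is completable if $R$ is a commutative local ring in which $r!$ is a unit. This solves a problem of Suslin. The same conclusion follows for Laurent polynomials and formal Laurent series over $R$. For each prime $p\leq r$ we give a counterexample of characteristic $p$.

As consequences, we obtain the Hermite ring conjecture for all commutative $\Q$-algebras and the Bass--Quillen conjecture for all regular local rings whose residue characteristic exceeds their dimension.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A unimodular row over a commutative ring is \emph{completable} if it is the first row of an invertible matrix or, equivalently, if its kernel is free. Suslin's Problem asks if all unimodular rows of length $r+1$ over $R[t]$ are completable whenever $R$ is a commutative local ring in which $r!$ is a unit \cite[Problem~4]{Sus77}. A ring is \emph{Hermite} if all its unimodular rows are completable, and Lam's Hermite ring conjecture predicts that this property passes from a ring $A$ to $A[t]$ (see \cite[\S V.3]{Lam}).

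Let $R\langle t\rangle$ be the ring obtained from $R[t]$ by inverting the monic polynomials. For local $R$, Sch\"appi showed that the rings $R[t]$, $R[t,t^{-1}]$, $R\langle t\rangle$, and $R(\!(t)\!)$ are all Hermite as soon as one of them is, and that this equivalence holds for each length of rows separately \cite[Theorems~1.2 and~2.4]{Sch22}. Parts of the equivalence can also be found in \cite[Theorem~A]{BR} and \cite[Theorem~2.1.25]{BC}. Our main result says that the equivalent conditions are true under Suslin's hypothesis.

\begin{thm}\label{thm:main}
Let $r\geq 2$ and let $R$ be a commutative local ring in which $r!$ is a unit. Then all unimodular rows of length $r+1$ over the rings
\[
R[t],\qquad R[t,t^{-1}],\qquad R\langle t\rangle,\qquad R(\!(t)\!)
\]
are completable. In particular, these four rings are Hermite if $R$ contains $\Q$.
\end{thm}

The earlier results on Suslin's Problem for singular $R$ require $r$ to be large compared to the dimension $d$ of the noetherian ring $R$. Roitman treated rings of positive characteristic in the range $r\geq d/2+1$ \cite{Roi}, and Rao settled the cases $r=d$ and $d=3$ \cite{Rao88, Rao91}. In the other direction, Sch\"appi disproved the Hermite ring conjecture with a row of length $3$ in characteristic $2$ \cite{Sch23}. The next theorem shows that Suslin's hypothesis is optimal for every $r$. In particular, the Hermite ring conjecture fails in every positive characteristic.

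\begin{thm}\label{thm:equivalence}
Let $r\geq 2$ and let $\Gamma$ be a commutative ring. The following conditions are equivalent:
\begin{enumerate}
\item[(i)] The integer $r!$ is a unit in $\Gamma$;
\item[(ii)] For each commutative $\Gamma$-algebra $A$, a unimodular row $v(t)$ of length $r+1$ over $A[t]$ is completable as soon as $v(0)$ is completable;
\item[(iii)] For each commutative local $\Gamma$-algebra $R$, every unimodular row of length $r+1$ over $R[t]$ is completable.
\end{enumerate}
\end{thm}

The counterexamples are explicit. If $k$ is a field of characteristic $p$ with $0<p\leq r$, then $(1+zt,x_1,\ldots,x_r)$ is not completable over $R[t]$, where $R$ is the local ring at the origin of the quadric cone $z^2=x_1y_1+\ldots+x_ry_r$ over $k$.

In characteristic zero we obtain the conjecture $(\mathrm{H}[\ca{H}_{\Q}])$ of \cite{Sch22} and a positive answer to \cite[Question~1.5]{Sch22} for rational coefficients.

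\begin{cor}\label{cor:Hermite}
Let $A$ be a commutative $\Q$-algebra.
\begin{enumerate}
\item[(i)] If $A$ is Hermite, then so is every $\mathbb{N}$-graded commutative ring with degree $0$ part $A$, for example $A[t_1,\ldots,t_n]$.
\item[(ii)] A finitely generated projective $A[t_1,\ldots,t_n]$-module which is stably extended from $A$ is extended from $A$.
\end{enumerate}
\end{cor}

Theorem~\ref{thm:main} includes rings of mixed characteristic, so it applies to the Bass--Quillen conjecture. That conjecture is known for unramified regular local rings by work of Lindel and Popescu \cite{Lin, Pop}. For arbitrary regular local rings it was known up to dimension $3$: Rao proved it there for residue characteristic at least $5$ \cite{Rao88}, and Li recently removed this restriction \cite{Li}. The following result covers ramified rings of every dimension.

\begin{cor}\label{cor:BQ}
Let $R$ be a commutative regular noetherian ring of dimension at most $d$ in which $d!$ is a unit. Then every finitely generated projective $R[t_1,\ldots,t_n]$-module is extended from $R$.
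\end{cor}

To prove Theorem~\ref{thm:main}, we lift the row to the henselization of a smooth scheme, where vector bundles are governed by motivic homotopy theory \cite{AHW}. By Suslin's theorem on rows of the form $(a_0^{r!},a_1,\ldots,a_r)$, the classifying map of the kernel factors through a motivic Moore space. We then prove a rigidity theorem for maps into this space.

Several of the ideas have precedents. The stable analogue of our theorem is Weibel's result that $NK_\ast(A)$ is a $\Z[1/m]$-module if $m$ is a unit in $A$ \cite{Wei}. Henselian smooth lifts are a familiar tool in $K$-theory, see \cite{Gab92} and \cite[Appendix~A]{EHKSY}. Deriving rigidity from divisibility in Picard groups of curves goes back to \cite{Sus83, GT, Gab92, SV}, and the quadratic form of the torsion condition which we use appears in \cite{AD}. Over fields, the arguments of \S\ref{section:Moore} are close to the localization theory of \cite{AFH}.

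Our method says nothing about the Bass--Quillen conjecture when the residue characteristic is at most the dimension. The counterexamples above are singular of dimension $2r$, while the one in \cite{Sch23} has $r=2$ and dimension $3$. This suggests the following question.

\begin{question}
Given $r\geq 2$, what is the least dimension of a noetherian local ring $R$ for which $R[t]$ has a non-completable unimodular row of length $r+1$?
\end{question}

\section{Cohomology of acyclic curves}\label{section:curves}

From now on we fix $r\geq 2$ and we put $m=r!$, an even number. A \emph{power of $m$} is a number $m^a$ with $a\geq 1$, and a group is \emph{$m$-primary} if each element is killed by a power of $m$. A scheme is \emph{essentially smooth} over a base if it is a cofiltered limit of smooth schemes of finite type along affine \'etale maps. Sheaves and motivic spaces are evaluated on such schemes by taking colimits. Unless indicated otherwise, sheaves and cohomology refer to the Nisnevich topology.

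In this section $k$ is a perfect field in which $m$ is invertible. Sheaves are only evaluated on schemes and fields which are essentially smooth over $k$. Our goal is Corollary~\ref{cor:rigidity}, which says that suitable torsion theories do not see the difference between an \'etale acyclic curve and a point.

Let $F$ be a strictly $\A^1$-invariant sheaf of abelian groups on smooth $k$-schemes. Its contraction $F_{-1}$ sends $X$ to the kernel of the evaluation map $F(X\times\Gm)\to F(X)$ at $1$. We use the following standard facts from \cite[Chapters~2--5]{Mor}; see also \cite{Bac}.

\begin{enumerate}
\item[(F1)] The sheaf $F_{-1}$ is strictly $\A^1$-invariant and is a module over the sheaf of Grothendieck--Witt rings. For a unit $u$ on $X$ and $\alpha\in F_{-1}(X)$, let $[u]\alpha\in F(X)$ be the pullback of $\alpha$ along the graph of $u$. Put $h=1+\langle-1\rangle$. Let $j_\epsilon=\frac{j}{2}h$ for even $j$ and $j_\epsilon=1+\frac{j-1}{2}h$ for odd $j$. The $j$-th power map of $\Gm$ acts on $F_{-1}$ by $j_\epsilon$, so $[u^j]\alpha=[u](j_\epsilon\alpha)$.
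\item[(F2)] (Purity) If $Y\subseteq X$ is an essentially smooth divisor and $Y'\subseteq Y$ is closed, then an equation of $Y$ in a neighbourhood of $Y$ determines isomorphisms $H^{q+1}_{Y'}(X,F)\cong H^q_{Y'}(Y,F_{-1})$. They are compatible with localization sequences and with pro-\'etale pullback.
\item[(F3)] If $X$ is integral with function field $L$, then $F(X)\to F(L)$ is injective. If $X$ is also noetherian of dimension $1$, then the sequence
\[
0\to F(X)\to F(L)\xrightarrow{\ \partial\ }\bigoplus\nolimits_{w}H^1_w(X,F)\to H^1(X,F)\to 0
\]
is exact, where $w$ runs through the closed points. A uniformizer $\varpi$ at $w$ identifies $H^1_w(X,F)$ with $F_{-1}(\kappa(w))$. For $u\in\ca{O}_{X,w}^\times$ and $\alpha\in F_{-1}(\ca{O}_{X,w})$ we then have
\begin{equation}\label{eqn:residue}
\partial_w\bigl([u\varpi^j]\alpha\bigr)=j_\epsilon\langle u(w)\rangle\,\alpha(w).
\end{equation}
\end{enumerate}

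If $a$ is a constant section of $\PP^1_X$, then restriction from $\PP^1_X$ to the complement $\A^1_X$ of $a$ is surjective on cohomology. Hence the map
\begin{equation}\label{eqn:P1}
H^q(X,F_{-1})\cong H^{q+1}_{a}(\PP^1_X,F)\longrightarrow H^{q+1}(\PP^1_X,F)
\end{equation}
is injective.

The sheaves we will meet need not be torsion over formally real fields. This is the reason for the following definition.

\begin{dfn}
A strictly $\A^1$-invariant sheaf $F$ is \emph{negligible} if $F(L)$ is $m$-primary for every field $L$ which contains a square root of $-1$.
\end{dfn}

\begin{lemma}\label{lemma:negligible}
If $F$ is negligible, then so is $F_{-1}$. Moreover, for every field $L$ and every $\alpha\in F_{-1}(L)$ there is a power $N$ of $m$ with $N_\epsilon\alpha=0$.
\end{lemma}

\begin{proof}
The first claim holds because $F_{-1}(L)\subseteq F(L(t))$. It implies the second if $-1$ is a square in $L$. Otherwise, choose a multiple $\beta=m^a\alpha$ which vanishes over $L(\sqrt{-1})$. By \eqref{eqn:residue}, the element $[t^2+1]\beta\in F(L(t))$ has no residues on $\A^1_L$. It is therefore constant, and evaluation at $t=0$ shows that it is zero. Its residue at infinity is $-h\beta$. Thus $h\beta=0$, and $N=m^{a+1}$ has the required property.
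\end{proof}

Note that $N_\epsilon\alpha=0$ implies $j_\epsilon\alpha=0$ for $j\equiv 0\pmod N$ and $j_\epsilon\alpha=\alpha$ for $j\equiv 1\pmod N$.

\begin{dfn}\label{dfn:acyclic}
Let $\kappa$ be a field which is essentially smooth over $k$. An \emph{acyclic curve} over $\kappa$ is a noetherian scheme $U$ over $\A^1_\kappa=\Spec\kappa[t]$, together with a point $o\in U(\kappa)$ at which $t$ vanishes, such that the following hold:
\begin{enumerate}
\item[(i)] The scheme $U$ is a cofiltered limit of connected affine \'etale $\A^1_\kappa$-schemes $C$, called \emph{stages}. Each stage is isomorphic to a locally closed subscheme of $\A^2_\kappa$, and $o$ is the only zero of $t$ on it;
\item[(ii)] For each separably closed field $\Omega\supseteq\kappa$ and each power $N$ of $m$, the cohomology $H^\ast_{\et}(U_\Omega,\Z/N)$ is $\Z/N$, concentrated in degree $0$.
\end{enumerate}
\end{dfn}

For a finite extension $\kappa'$ of $\kappa$, the scheme $U_{\kappa'}$ is noetherian, regular, and connected, hence integral. The stages are geometrically integral since they have a rational point. Condition~(ii) enters the argument through the existence of two rational functions.

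\begin{lemma}\label{lemma:functions}
Let $C$ be a stage of an acyclic curve $U$ and let $N$ be a power of $m$.
\begin{enumerate}
\item[(i)] Let $\kappa'$ be a finite extension of $\kappa$, let $w\in C(\kappa')$, and let $Y\subseteq U_{\kappa'}$ be the preimage of $w\in C_{\kappa'}$. There is a nonzero rational function $f$ on $U_{\kappa'}$ such that $f/(t-t(w))$ is regular with value $1$ at the points of $Y$, and such that $N$ divides the order of $f$ at all other closed points.
\item[(ii)] Let $L$ be the function field of $U$, and let $s_0,s_1\in C(L)$ be given by $o$ and by the generic point of $U$. Let $\overline{C}$ be an integral projective curve over $L$ which contains $C_L$ as an open subscheme. There is a rational function $f$ on $\overline{C}$ which is regular with value $1$ at the points of $\overline{C}\setminus C_L$, and whose divisor on $C_L$ is congruent to $s_1-s_0$ modulo $N$.
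\end{enumerate}
\end{lemma}

\begin{proof}
Part~(i). Let $\Delta\subseteq C\times_\kappa U$ be the graph of $U\to C$. By acyclicity and smooth base change, restriction to $C\times o$ is an isomorphism
\[
H^2_{\et}(C\times_\kappa U,\mu_N)\to H^2_{\et}(C,\mu_N).
\]
The divisor $\Delta$ restricts to $o=\operatorname{div}(t)$. The Kummer sequence thus provides a line bundle $\ca{L}$ and an isomorphism $\theta\colon\ca{L}^{\otimes N}\cong\ca{O}(\Delta)$.

Let $t_C$ and $t_U$ be the two pullbacks of $t$. Since $C$ is \'etale over $\A^1_\kappa$, the function $\delta=t_U-t_C$ is an equation of $\Delta$ near $\Delta$. So $\delta^{-1}$ trivializes the $N$-th power of $\ca{L}|_\Delta$, which defines a $\mu_N$-torsor on $\Delta\cong U$. We twist $(\ca{L},\theta)$ by the inverse of the pullback of this torsor to $C\times_\kappa U$. Afterwards $\ca{L}|_\Delta$ has a generator $e$ with $\theta(e^N)=\delta^{-1}$.

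Now pull back along $w\times\mathrm{id}\colon U_{\kappa'}\to C\times_\kappa U$. The divisor $\Delta$ becomes the finite reduced scheme $Y$, and $\delta$ becomes $t-t(w)$. Choose a nonzero rational section $s$ of the pullback of $\ca{L}$ which is regular along $Y$ with value $e$. Then $f=\theta(s^N)^{-1}$ is as required.

Part~(ii). Let $j\colon C_L\to\overline{C}$ be the inclusion and let $C_\infty$ be the reduced complement. The relative Picard group $\Pic(\overline{C},C_\infty)$ is the group of divisors on $C_L$ modulo the divisors of functions which are regular with value $1$ along $C_\infty$ (see \cite[\S 2]{SV}). By the Kummer sequence, the cycle class map embeds $\Pic(\overline{C},C_\infty)/N$ in $H^2_{\et}(\overline{C},j_!\mu_N)$. So we have to show that $s_0$ and $s_1$ have the same cycle class.

Write $p\colon C_L\to\Spec L$ and $p'\colon U_L\to\Spec L$ for the structure maps. Poincar\'e duality identifies $H^2_{\et}(\overline{C},j_!\mu_N)$ with $\Hom(Rp_\ast\Z/N,\Z/N)$, computed in the derived category of \'etale $\Z/N$-sheaves on $\Spec L$. The class of a rational point $s$ corresponds to $s^\ast$. Both $s_0$ and $s_1$ lift to $U_L$, so both $s_i^\ast$ factor through $Rp'_\ast\Z/N$. The unit $\Z/N\to Rp'_\ast\Z/N$ is an isomorphism by acyclicity, and every section of $p'$ induces its inverse. Hence $s_0^\ast=s_1^\ast$.
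\end{proof}

The next proposition is the heart of the argument. Since $F$ is not assumed to have transfers, we place the curve on a surface and use the cohomology of the surface instead.

\begin{prop}\label{prop:rigidity}
Let $U$ be an acyclic curve over $\kappa$ and let $F$ be negligible. Then:
\begin{enumerate}
\item[(i)] The group $H^1(U,F_{-1})$ is zero;
\item[(ii)] The homomorphism $o^\ast\colon F_{-2}(U)\to F_{-2}(\kappa)$ is injective.
\end{enumerate}
\end{prop}

\begin{proof}
Part~(i). Fix a stage $C$. We first claim that for a finite extension $\kappa'$ of $\kappa$ and $w\in C(\kappa')$, the map
\begin{equation}\label{eqn:point}
H^1_w(C_{\kappa'},F_{-1})\longrightarrow H^1(U_{\kappa'},F_{-1})
\end{equation}
is zero. We use $t-t(w)$ as a uniformizer at $w$ and at the points of its preimage $Y$. An element of the source then corresponds to some $\beta\in F_{-2}(\kappa')$, and its image is represented by the family of restrictions of $\beta$ to the points of $Y$. Choose $N$ with $N_\epsilon\beta=0$ by Lemma~\ref{lemma:negligible}, and choose $f$ as in Lemma~\ref{lemma:functions}(i). By \eqref{eqn:residue}, the family in question is $\partial([f]\beta)$. This proves the claim.

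By the injectivity of \eqref{eqn:P1}, it suffices to show that $H^2(\PP^1_C,F)\to H^2(\PP^1_U,F)$ is zero for each stage $C$. The generic fibre of $\PP^1_C\to C$ has no cohomology in degree $2$. Therefore the source is generated by the images of the groups $H^2_{\PP^1_y}(\PP^1_C,F)$, where $y\in C$ is a closed point.

The field $\kappa'=\kappa(y)$ is separable over $\kappa(t(y))$, so it is a simple extension of $\kappa$ by the primitive element theorem. Choose a closed point $z\in\A^1_\kappa$ and a $\kappa$-isomorphism $\kappa(z)\cong\kappa'$. This determines a point $w\in\PP^1_C$ which is a $\kappa'$-rational point of both curves $\PP^1_y$ and $z\times C\cong C_{\kappa'}$. Since $H^1(\PP^1_y\setminus w,F_{-1})=0$, purity shows that
\[
H^2_w(\PP^1_C,F)\longrightarrow H^2_{\PP^1_y}(\PP^1_C,F)
\]
is surjective. On the other hand, the map $H^2_w(\PP^1_C,F)\to H^2(\PP^1_U,F)$ factors through
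\[
H^2_w(\PP^1_C,F)\longrightarrow H^2_{z\times U}(\PP^1_U,F).
\]
Purity for $z\times C$ identifies this last map with \eqref{eqn:point}, so it is zero.

Part~(ii). An element of the kernel comes from some $\alpha\in F_{-2}(C)$ with $\alpha(o)=0$, where $C$ is a stage. By Lemma~\ref{lemma:negligible} and (F3), we have $N_\epsilon\alpha=0$ for some power $N$ of $m$. In the notation of Lemma~\ref{lemma:functions}(ii), we know that $\alpha(s_0)=0$, and by (F3) it suffices to show that $\alpha(s_1)=0$.

Embed $C_L$ in $\A^2_L$ and let $\overline{C}$ be its closure in $X=\PP^1_L\times\PP^1_L$, with generic point $\eta$. Choose $f$ as in Lemma~\ref{lemma:functions}(ii). By means of an equation of $\overline{C}\cap\A^2_L$, we regard $[f]\alpha\in F_{-1}(\kappa(\eta))$ as an element $\beta$ of $H^1_\eta(X,F)$. The composite
\[
H^1_\eta(X,F)\xrightarrow{\ d\ }\bigoplus_{w\in\overline{C}\text{ closed}}H^2_w(X,F)\longrightarrow H^2(X,F)
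\]
is zero. We compute the components of $d\beta$.

For $w\in C_L$, purity identifies the component with $\partial_w([f]\alpha)$. By \eqref{eqn:residue}, this is zero for $w\neq s_1$, and it is of the form $\langle u\rangle\alpha(s_1)$ with $u\in L^\times$ for $w=s_1$.

For $w\notin C_L$, the curve $\overline{C}$ may be singular at $w$. By excision, the component can be computed on the henselization of $X$ at $w$. It therefore only depends on the restrictions of $[f]\alpha$ to the generic points of $\Spec\ca{O}^h_{\overline{C},w}$. Since $f(w)=1$, Hensel's Lemma gives $f=g^N$ in $\ca{O}^h_{\overline{C},w}$. These restrictions are thus equal to $[g](N_\epsilon\alpha)=0$, and the component vanishes.

It follows that $\langle u\rangle\alpha(s_1)$ lies in the kernel of $H^2_{s_1}(X,F)\to H^2(X,F)$. As $s_1$ is an $L$-rational point of $X$, two applications of \eqref{eqn:P1} show that this kernel is zero. Hence $\alpha(s_1)=0$.
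\end{proof}

A \emph{motivic space} is an $\A^1$-invariant Nisnevich sheaf of spaces on smooth schemes. All fibres and cofibres are understood in the homotopical sense, and $\pi_j\ca{G}$ denotes the homotopy sheaves of a pointed motivic space $\ca{G}$. We write $T=\A^1/\Gm$ and we let $\Omega_T^c\ca{G}$ be the motivic space of pointed maps from $T^{\wedge c}$ to $\ca{G}$. Over $k$, Morel showed that $\pi_1\ca{G}$ is strongly $\A^1$-invariant, that $\pi_j\ca{G}$ is strictly $\A^1$-invariant for $j\geq 2$, and that
\begin{equation}\label{eqn:loops}
\pi_j(\Omega^c_T\ca{G})\cong(\pi_{j+c}\ca{G})_{-c}\qquad(j\geq 0,\ c\geq 1)
\end{equation}
(see \cite[Theorem~6.1, Corollary~6.2, and Theorem~6.13]{Mor}, applied to the component of the base point).

\begin{cor}\label{cor:rigidity}
Let $\ca{G}$ be a pointed motivic space over $k$ such that $\pi_j\ca{G}$ is negligible for all $j\geq 2$. Let $c\geq 2$ and $\ca{E}=\Omega^c_T\ca{G}$. Then for each acyclic curve $U$ over $\kappa$, the fibre of $o^\ast\colon\ca{E}(U)\to\ca{E}(\kappa)$ is connected.
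\end{cor}

\begin{proof}
The map $o^\ast$ has a section, so it suffices to show that it has trivial kernel on $\pi_0$. Since $U$ has dimension $1$, the Postnikov tower gives an exact sequence
\[
H^1(U,\pi_1\ca{E})\longrightarrow\pi_0\bigl(\ca{E}(U)\bigr)\longrightarrow(\pi_0\ca{E})(U).
\]
By \eqref{eqn:loops} and Lemma~\ref{lemma:negligible}, both $\pi_0\ca{E}$ and $\pi_1\ca{E}$ are twofold contractions of negligible sheaves. Proposition~\ref{prop:rigidity} shows that the first group is zero and that the last group embeds in $(\pi_0\ca{E})(\kappa)$.
\end{proof}

\section{A motivic Moore space}\label{section:Moore}

We now work over $\Lambda=\Z[1/m]$. Let $Z=\A^{r+1}_\Lambda\setminus 0$, with base point $e=(1,0,\ldots,0)$. Maps from an affine $\Lambda$-scheme to $Z$ are unimodular rows of length $r+1$.

\begin{dfn}
The \emph{Moore space} $\ca{M}$ is the cofibre, in pointed motivic spaces over $\Lambda$, of the map $\varphi\colon Z\to Z$ given by $\varphi(a_0,\ldots,a_r)=(a_0^m,a_1,\ldots,a_r)$.
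\end{dfn}

\begin{lemma}\label{lemma:criterion}
Let $U$ be an essentially smooth affine $\Lambda$-scheme and let $g\colon U\to Z$ be a unimodular row. If the class of $g$ in $\pi_0(\ca{M}(U))$ is trivial, then $g$ is completable.
\end{lemma}

\begin{proof}
A limit argument reduces the claim to the case where $U$ is smooth and affine. Let $\ca{B}=L_{\mot}B\mathrm{GL}_r$, where $L_{\mot}$ denotes motivic localization. By \cite[Theorem~1]{AHW}, the set $\pi_0(\ca{B}(U))$ is the set of isomorphism classes of vector bundles of rank $r$ on $U$. The kernel of the universal row defines a map $Z\to\ca{B}$, and it suffices to factor this map through $\ca{M}$.

Let $Q$ be the affine quadric $\sum_{i=0}^r a_ib_i=1$. The projection $Q\to Z$ is a bundle of affine spaces, hence a motivic equivalence. By Suslin's theorem \cite{Sus77} (see also \cite[\S III.4]{Lam}), the row $(a_0^{r!},a_1,\ldots,a_r)$ is completable over $Q$. Thus the composite of $\varphi$ and $Z\to\ca{B}$ is nullhomotopic, which gives the factorization.
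\end{proof}

In order to apply \S\ref{section:curves}, we break $\ca{M}$ up into motivic spaces $\ca{G}_k$ over the residue fields $k$ of $\Lambda$. Let $\ca{G}_{\Q}$ be the restriction of $\ca{M}$ to smooth $\Q$-schemes. For $k=\F_p$ with $p\nmid m$, let $\ca{G}_k=i^!\ca{M}$, where $i\colon\Spec k\to\Spec\Lambda$ is the inclusion. The gluing theorem of Morel and Voevodsky (\cite[\S 3, Theorem~2.21]{MV}, see \cite[\S 5]{Hoy} for the pointed version) gives a fibre sequence
\begin{equation}\label{eqn:gluing}
\ca{G}_k(W_k)\longrightarrow\ca{M}(W)\longrightarrow\ca{M}(W[1/p])
\end{equation}
which is natural in the essentially smooth $\Lambda$-scheme $W$.

The proposition below is proved in three steps. We first compute the cohomology of $\ca{M}$. Over a field, the Hurewicz theorem turns this into a statement about homotopy sheaves. In mixed characteristic Morel's theorems are not available, and we use \eqref{eqn:gluing} in their place.

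\begin{prop}\label{prop:Moore}
For each residue field $k$ of $\Lambda$ and each $j\geq 2$, the sheaf $\pi_j\ca{G}_k$ is negligible.
\end{prop}

\begin{proof}
\emph{Step 1: cohomology.} The standard open cover identifies $Z$, up to motivic equivalence, with the join of $r+1$ copies of $\Gm$, that is, with $S^r\wedge\Gm^{\wedge(r+1)}$. Under this identification, $\varphi$ is induced by the $m$-th power map of the first copy. Thus $\ca{M}=L_{\mot}\ca{Y}$ for the Nisnevich sheaf
\[
\ca{Y}=S^r\wedge\operatorname{cofib}\bigl(\Gm\xrightarrow{\ m\ }\Gm\bigr)\wedge\Gm^{\wedge r},
\]
which is simply connected since $r\geq 2$. This description is preserved by essentially smooth base change.

Let $k_0$ be a perfect field over $\Lambda$ which is not formally real, and let $M$ be a strictly $\A^1$-invariant sheaf of $\Lambda$-modules over $k_0$. The reduced cohomology of $S^r\wedge\Gm^{\wedge(r+1)}$ with coefficients in $M$ is $M_{-r-1}(k_0)$, placed in degree $r$. By (F1), $\varphi$ acts on it by $\frac{m}{2}h$. The element $h-2$ of the Grothendieck--Witt ring of $k_0$ is killed by a power of $2$. So $\varphi$ acts by $m$, which is invertible, and we obtain
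\begin{equation}\label{eqn:vanishing}
\widetilde{H}^\ast(\ca{Y}_{k_0},M)=0.
\end{equation}

We will use this together with the following observation, valid over any of our base rings. Assume that the reduced homology sheaves $\widetilde{H}_q(\ca{M};\Lambda)$ of the Nisnevich sheaf $\ca{M}$ vanish for $q<j$, and that $M=\widetilde{H}_j(\ca{M};\Lambda)$ is strictly $\A^1$-invariant. Then
\begin{equation}\label{eqn:Hurewicz}
\Hom(M,M)\cong\widetilde{H}^j(\ca{M},M)\cong\widetilde{H}^j(\ca{Y},M).
\end{equation}

\emph{Step 2: characteristic zero.} Restrict $\ca{M}$ to an algebraic extension $k_0$ of $\Q$ which is not formally real. By Morel's connectivity theorem \cite[Theorem~6.38]{Mor}, the restriction is simply connected. We claim that all its homotopy sheaves are $m$-primary. If not, let $j$ be minimal with $M=(\pi_j\ca{M})[1/m]\neq 0$. This sheaf is strictly $\A^1$-invariant. The Hurewicz theorem modulo $m$-primary groups, applied to the stalks, shows that \eqref{eqn:Hurewicz} applies. Now \eqref{eqn:vanishing} gives $M=0$, a contradiction. The case $k_0=\Q(\sqrt{-1})$ proves the proposition for $k=\Q$.

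\emph{Step 3: the case $k=\F_p$.} Let $V$ be the henselization of $\Z_{(p)}$. Its fraction field $K$ is algebraic over $\Q$, and it is not formally real because $1-p$ is a square in it. We restrict $\ca{M}$ to smooth $V$-schemes. It is connected, since $L_{\mot}$ preserves connected sheaves \cite[\S 2, Corollary~3.22]{MV}.

We claim that each homomorphism from $\pi_1\ca{M}$ to an $\A^1$-invariant sheaf of groups $H$ is trivial. Such a homomorphism corresponds to a pointed map $\ca{M}\to BH$; let $\ca{M}'$ be its fibre. For smooth $W$, the fibre of $BH(W)\to BH(\A^1_W)$ over the trivial torsor is contractible. Indeed, a torsor on $W$ which becomes trivial on $\A^1_W$ is trivial, and $H(W)=H(\A^1_W)$. It follows that $\ca{M}'(W)\simeq\ca{M}'(\A^1_W)$, so $\ca{M}'$ is a motivic space. Since $\ca{Y}$ is simply connected, the map $\ca{Y}\to\ca{M}$ lifts to $\ca{M}'$. By the universal property of $L_{\mot}$, the map $\ca{M}'\to\ca{M}$ has a section. This proves the claim.

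For a sheaf $G$ over $k$, write $i_\ast G$ for the sheaf $W\mapsto G(W_k)$ over $V$. If $W$ is henselian local, then $W_k$ is henselian local or empty. Thus $i_\ast$ commutes with homotopy sheaves, and $H^\ast(W,i_\ast G)=H^\ast(W_k,G)$ for abelian $G$ and smooth $W$. Smooth $k$-schemes lift locally to $V$, so each stalk of $G$ is a stalk of $i_\ast G$.

By \eqref{eqn:gluing}, the sheaf $\pi_1\ca{M}$ acts on $i_\ast\pi_q\ca{G}_k$ for $q\geq 1$. These sheaves are $\A^1$-invariant, hence so are their sheaves of automorphisms. By the claim, the actions are trivial. In particular, $\pi_1\ca{G}_k$ is abelian.

Suppose that $(\pi_j\ca{G}_k)[1/m]\neq 0$ for some $j\geq 1$. Take $j$ minimal and call this sheaf $M$; it is strictly $\A^1$-invariant (for $j=1$ by \cite[Theorem~5.46]{Mor}). Let $W$ be the henselization of a smooth $V$-scheme at a point. From \eqref{eqn:gluing} we get a fibre sequence of connected spaces
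\[
F^\circ\longrightarrow\ca{M}(W)\longrightarrow J.
\]
Here $F^\circ$ is the base component of $\ca{G}_k(W_k)$, and $J$ is the cover of the base component of $\ca{M}(W_K)$ whose fundamental group is the image of $\pi_1(\ca{M}(W))$.

The scheme $W_K$ has finite dimension. By Step~2 for $k_0=K$ and the Postnikov tower, the group $\pi_1J$ is solvable and all homotopy groups of $J$ are $m$-primary. A solvable torsion group is locally finite, so $\widetilde{H}_\ast(J;\Lambda)=0$. Since the actions above are trivial, the space $F^\circ$ is simple. Therefore $\widetilde{H}_q(F^\circ;\Lambda)$ is zero for $q<j$ and is $M(W_k)$ for $q=j$, and $\pi_1J$ acts trivially on the latter group. By the Serre spectral sequence, $F^\circ\to\ca{M}(W)$ induces an isomorphism on $\Lambda$-homology in degrees $\leq j$.

Thus $\widetilde{H}_q(\ca{M};\Lambda)=0$ for $q<j$ and $\widetilde{H}_j(\ca{M};\Lambda)\cong i_\ast M$. The sheaf $i_\ast M$ is nonzero and strictly $\A^1$-invariant. From \eqref{eqn:Hurewicz} and \eqref{eqn:vanishing} we get
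\[
\Hom(i_\ast M,i_\ast M)\cong\widetilde{H}^j(\ca{Y}_V,i_\ast M)\cong\widetilde{H}^j(\ca{Y}_k,M)=0,
\]
which is absurd. So all sheaves $\pi_j\ca{G}_k$ with $j\geq 1$ are $m$-primary.
\end{proof}

\section{Unimodular rows over henselizations}\label{section:henselization}

This section contains the solution of Suslin's Problem. The argument has the following steps.
\begin{enumerate}
\item[(1)] We lift the given row to a henselization $U$ of the affine line over an essentially smooth $\Lambda$-scheme $S$.
\item[(2)] We show that the fibres of $U\to S$ are acyclic curves.
\item[(3)] For a generic lift, the class of the row in $\ca{M}$ is trivial outside a closed subset of $S$ of fibrewise codimension at least $2$.
\item[(4)] Using purity and Corollary~\ref{cor:rigidity}, we shrink this closed subset until it is empty.
\end{enumerate}

Let $P_0$ be a polynomial ring over $\Lambda$ in finitely many variables and let $I\subseteq P_0$ be an ideal. Let $P$ be the henselization of $P_0$ along $I$ and let $B$ be the henselization of $P[t]$ along $IP[t]$. We put $S=\Spec P$ and $U=\Spec B$. Both schemes are essentially smooth over $\Lambda$ and noetherian \cite[Tag~0AGV]{Stacks}. We have $B/IB=(P_0/I)[t]$. Since henselization commutes with quotients, we also have $B/tB=P$, which defines a section $o\colon S\to U$.

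\begin{lemma}\label{lemma:fibres}
For each $x\in S$, the fibre $U_x$ is an acyclic curve over $\kappa(x)$.
\end{lemma}

\begin{proof}
We begin with Condition~(ii) of Definition~\ref{dfn:acyclic}. Put $S_0=\Spec P/IP$. By Gabber's theorem \cite{Gab94}, the \'etale cohomology of a torsion sheaf on an affine scheme is unchanged by restriction to a closed subscheme along which it is henselian. Combining this with homotopy invariance \cite[XV, \S 2]{SGA4}, we get
\[
H^\ast_{\et}(S,\ca{K})\cong H^\ast_{\et}(S_0,\ca{K})\cong H^\ast_{\et}(\A^1_{S_0},\ca{K})\cong H^\ast_{\et}(U,\ca{K})
\]
for each bounded below complex $\ca{K}$ of $\Z/N$-sheaves on $S$. Take $\ca{K}=R\gamma_\ast\Z/N$ for a geometric point $\gamma\colon\Spec\Omega\to S$. As $U$ is a cofiltered limit of smooth affine $S$-schemes, smooth base change \cite[XVI, \S 1]{SGA4} identifies the last group with $H^\ast_{\et}(U_\Omega,\Z/N)$. The first group is $H^\ast_{\et}(\Omega,\Z/N)$, so Condition~(ii) holds.

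For Condition~(i), write $E=P[t]$. The ring $B$ is the filtered colimit of the \'etale $E$-algebras $E'$ with $E'/IE'=E/IE$. We check that those for which $\Spec E'$ is locally closed in $\A^1_E=\A^2_P$ are cofinal. By Zariski's Main Theorem, $\Spec E'$ is open in the spectrum of a finite $E$-algebra $E''$, and $E'/IE'$ is a direct factor of $E''/IE''$. Let $y\in E''$ lift the corresponding idempotent, and let $\mathfrak{a}$ be the ideal of the subring $E[y]\subseteq E''$ generated by $I$ and $y-1$. Then $E''/\mathfrak{a}E''=E/IE$. By Nakayama's Lemma, $E[y]_a=E''_a$ for some $a\in 1+\mathfrak{a}$. The image of $\Spec E''\setminus\Spec E'$ in $\Spec E[y]$ is closed and disjoint from $V(\mathfrak{a})$, so we can also arrange that $a$ vanishes on it. Then $E'_a=E[y]_a$ is a refinement of $E'$ of the required kind.

Thus $U_x$ is a limit of affine \'etale $\A^1_{\kappa(x)}$-schemes which are locally closed in $\A^2_{\kappa(x)}$. We know that $U_x$ is connected and that $o$ is the only zero of $t$ on it. So the limit does not change if in each term we pass to the component of $o$ and remove the other zeros of $t$.
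\end{proof}

For a pointed motivic space $\ca{G}$ and a closed subset $Y\subseteq W$, we write $\Gamma_Y(W,\ca{G})$ for the fibre of $\ca{G}(W)\to\ca{G}(W\setminus Y)$.

\begin{lemma}\label{lemma:local}
Let $x\in S$ be a point of codimension $c\geq 2$ in its fibre over $\Spec\Lambda$. Put $S'=\Spec\ca{O}_{S,x}$ and $U'=U\times_SS'$. Then the fibre of
\[
o^\ast\colon\Gamma_{U_x}(U',\ca{M})\longrightarrow\Gamma_x(S',\ca{M})
\]
is connected.
\end{lemma}

\begin{proof}
Let $k$ be the prime field of $\kappa(x)$. The map in question is equivalent to
\[
o^\ast\colon\Gamma_{U_x}(U'_k,\ca{G}_k)\longrightarrow\Gamma_x(S'_k,\ca{G}_k).
\]
For $k=\Q$ this holds by definition. For $k=\F_p$ it follows from \eqref{eqn:gluing}, since removing $U_x$ and $x$ does not change $U'[1/p]$ and $S'[1/p]$.

As $k$ is perfect, the pairs $(S'_k,x)$ and $(U'_k,U_x)$ are limits of smooth closed pairs over $k$ of codimension $c$. A regular system of parameters of $S'_k$ trivializes both normal bundles, and $o$ respects these trivializations. The homotopy purity theorem \cite[\S 3, Theorem~2.23]{MV} is natural for morphisms of smooth closed pairs \cite[Theorem~3.23]{Hoy}. It therefore identifies our map with
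\[
o^\ast\colon(\Omega^c_T\ca{G}_k)(U_x)\longrightarrow(\Omega^c_T\ca{G}_k)(\kappa(x)).
\]
By Lemma~\ref{lemma:fibres} and Proposition~\ref{prop:Moore}, we can apply Corollary~\ref{cor:rigidity}.
\end{proof}

\begin{thm}\label{thm:Suslin}
Let $A$ be a commutative ring in which $r!$ is a unit and let $v(t)$ be a unimodular row of length $r+1$ over $A[t]$. If $v(0)$ is completable, then so is $v(t)$.
\end{thm}

\begin{proof}
After multiplication by a matrix in $\mathrm{GL}_{r+1}(A)$ we have $v(0)=e$. Let $d\geq 1$ bound the degrees of the entries $v_i$, and choose $w_i\in A[t]$ with $\sum v_iw_i=1$. Let $P_0$ be the polynomial ring over $\Lambda$ in variables $c_{ij}$ for $0\leq i\leq r$ and $1\leq j\leq d$, and in one more variable for each nonzero coefficient of the $w_i$. Let $n$ be the total number of variables. Define a row $g$ over $P_0[t]$ by
\[
g_0=1+\sum_{j=1}^dc_{0j}t^j\qquad\text{and}\qquad g_i=\sum_{j=1}^dc_{ij}t^j\quad(1\leq i\leq r).
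\]
The evident homomorphism $P_0\to A$ sends $g$ to $v$. Let $I$ be its kernel and form $S$ and $U=\Spec B$ as above. The row $g$ is unimodular over $B/IB=(P_0/I)[t]$, so it is unimodular over $B$. It suffices to complete it over $B$. By Lemma~\ref{lemma:criterion}, we only have to show that its class in $\pi_0(\ca{M}(U))$ is trivial.

For open $W\subseteq S$, put
\[
\ca{N}(W)=\fib\bigl(o^\ast\colon\ca{M}(U\times_SW)\to\ca{M}(W)\bigr).
\]
This is a Zariski sheaf of pointed spaces on $S$. Since $g\circ o=e$, the row $g$ defines a class $\xi\in\pi_0(\ca{N}(S))$. We will show that $\xi$ is trivial.

Let $D\subseteq\Spec P_0[t]$ be the common zero scheme of the $g_i$. The function $t$ is invertible on $D$, so the equations $g_i=0$ can be solved for the variables $c_{i1}$. Hence $D\cong\Gm\times\A^{n-r-1}$ over $\Lambda$. The closure of the image of $D$ in $\Spec P_0$ is irreducible and dominates $\Spec\Lambda$. All its fibres over $\Lambda$ therefore have dimension at most $n-r$. Let $W_0\subseteq S$ be the preimage of its complement. Since $S\to\Spec P_0$ is pro-\'etale, each point of $S\setminus W_0$ has codimension at least $r\geq 2$ in its fibre over $\Lambda$.

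Over $W_0$, the row $g$ is already unimodular on $\A^1_{W_0}$. So $\xi|_{W_0}$ comes from the fibre of $\ca{M}(\A^1_{W_0})\to\ca{M}(W_0)$, which is contractible. Since $S$ is noetherian, there is a maximal open set $W\supseteq W_0$ on which $\xi$ is trivial.

Assume that $Y=S\setminus W$ is not empty and let $x$ be the generic point of one of its components. For open $W'\subseteq S$, let $\ca{N}_Y(W')$ be the fibre of $\ca{N}(W')\to\ca{N}(W'\cap W)$. The class $\xi$ lifts to some $\xi'\in\pi_0(\ca{N}_Y(S))$. The colimit of the spaces $\ca{N}_Y(W')$ over the open neighbourhoods $W'$ of $x$ is the fibre considered in Lemma~\ref{lemma:local}, so it is connected. Thus $\xi'$ is trivial on some neighbourhood $W'$ of $x$. Zariski descent gives $\ca{N}_Y(W\cup W')\simeq\ca{N}_Y(W')$. Hence $\xi'$, and with it $\xi$, is trivial on $W\cup W'$. This contradicts the maximality of $W$, so $W=S$.
\end{proof}

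We can now deduce the positive results of the introduction.

\begin{cit}[Theorem~\ref{thm:main}]
Let $r\geq 2$ and let $R$ be a commutative local ring in which $r!$ is a unit. Then all unimodular rows of length $r+1$ over $R[t]$, $R[t,t^{-1}]$, $R\langle t\rangle$, and $R(\!(t)\!)$ are completable. In particular, these four rings are Hermite if $R$ contains $\Q$.
\end{cit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Unimodular rows over $R$ are completable, so Theorem~\ref{thm:Suslin} gives the claim for $R[t]$. By \cite[Theorem~2.4]{Sch22}, for local $R$ and fixed $r\geq 2$, the claims for the four rings are equivalent. The last assertion follows since rows of length at most $2$ are always completable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Hermite}]
For (i) we use the Swan--Weibel Homotopy Trick. Let $A'$ be graded with $A'_0=A$, and let $v$ be a unimodular row over $A'$. Let $v(t)$ be its image under the homomorphism $A'\to A'[t]$ which multiplies elements of degree $i$ by $t^i$. The row $v(0)$ is defined over $A$, so it is completable. By Theorem~\ref{thm:Suslin} the same holds for $v(t)$, and hence for $v=v(1)$.

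A module as in (ii) becomes stably free over $A_{\mathfrak{m}}[t_1,\ldots,t_n]$ for each maximal ideal $\mathfrak{m}$ of $A$. It is free over this ring by (i). By Quillen's Patching Theorem \cite[Theorem~1]{Qui} (see \cite[\S V.1]{Lam} for several variables), it is extended from $A$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BQ}]
For fixed $d$, the class of rings in the statement is closed under localization. It is also closed under $R\mapsto R\langle t\rangle$, since $\dim R\langle t\rangle=\dim R$ (see \cite[\S IV.1]{Lam}). By Quillen Induction \cite[\S V.3]{Lam}, it suffices to show that finitely generated projective $R[t]$-modules are free when $R$ is a local ring in this class. They are stably free because $R$ is regular, so we have to complete all unimodular rows over $R[t]$.

For rows of length $r+1$ with $2\leq r\leq d$, this is Theorem~\ref{thm:main}. If $r>d$, then the kernel of the row becomes free over the $d$-dimensional ring $R\langle t\rangle$ by Bass' Cancellation Theorem. It is then free over $R[t]$ by Horrocks' Theorem \cite[\S IV.2]{Lam}.
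\end{proof}

\section{Non-completable rows in small characteristic}\label{section:examples}

It remains to show that $r!$ has to be invertible. Let $k$ be a field and put
\[
A_n=k[z,x_1,\ldots,x_n,y_1,\ldots,y_n]\big/\bigl(z^2-\textstyle\sum_{i=1}^nx_iy_i\bigr).
\]
For a commutative $k$-algebra $A$ we write $\overline{K}_1(A)=K_1(A)/k^\times$. We first compute $\overline{K}_1(A_r)$, and then we recall an obstruction to completability which lives in this group. The computation is a $K$-theoretic form of Kn\"orrer periodicity.

\begin{lemma}\label{lemma:K1}
There is an isomorphism $(k,+)\to\overline{K}_1(A_n)$ which sends $\lambda$ to the transfer of the unit $1+\lambda z$ of $A_n/(x_1,\ldots,x_n)$.
\end{lemma}

\begin{proof}
This is clear for $A_0=k[z]/(z^2)$. For $n\geq 1$ we have $A_n/(x_n)=A_{n-1}[y_n]$. It suffices to show that pullback to this ring followed by transfer induces an isomorphism $\overline{K}_1(A_{n-1})\to\overline{K}_1(A_n)$.

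Write $\Spec A_{n-1}=V(g)\subseteq Y=\A^{2n-1}_k$ and $x=x_n$, $y=y_n$. Let $\widetilde{Y}$ be the blow-up of $Y\times\A^1_x$ in $V(g,x)\cong\Spec A_{n-1}$, with exceptional divisor $E$. One standard chart is $\{xy=g\}=\Spec A_n$, on which $E$ is given by $x=0$. The other one is $\{x=gw\}\cong Y\times\A^1_w$, which is smooth. The complement of the first chart is the divisor $D=\{w=0\}\cong Y$ in the second chart, and $\operatorname{div}(x)=D+E$.

Thomason's blow-up formula \cite{Tho} gives
\[
K_q(\widetilde{Y})\cong K_q(k)\oplus K_q(A_{n-1}),
\]
where the second summand is embedded by pullback to $E$, twisting by $\ca{O}_E(E)$, and pushforward. By excision and d\'evissage, the $K$-theory of $\widetilde{Y}$ with support in $D$ is $K_\ast(D)=K_\ast(k)$. It maps to $K_\ast(\widetilde{Y})$ by multiplication with
\[
[\ca{O}_D]=1-[\ca{O}(-D)]=1-[\ca{O}(E)]=-[\ca{O}_E(E)].
\]
Up to sign, this is the split injection of $K_\ast(k)$ into the second summand. The localization sequence \cite[Theorem~7.4]{TT} therefore gives $K_1(A_n)\cong k^\times\oplus\overline{K}_1(A_{n-1})$. Since $\ca{O}(E)$ is trivial on $\Spec A_n$, the second summand is embedded as claimed.
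\end{proof}

The Koszul complex of a unimodular row $v$ of length $r+1$ over $A$ is an acyclic complex of based free modules. Let $\tau(v)\in\overline{K}_1(A)$ be its Whitehead torsion. The Koszul complex of $(a,x_1,\ldots,x_r)$ is the cone of multiplication by $a$ on the Koszul complex of $(x_1,\ldots,x_r)$. So if $x_1,\ldots,x_r$ is a regular sequence, then $\tau(a,x_1,\ldots,x_r)$ is, up to sign, the transfer of the unit $a$ of $A/(x_1,\ldots,x_r)$.

The following lemma is essentially due to Suslin \cite[\S 2]{Sus82}; compare also \cite{ST}.

\begin{lemma}\label{lemma:obstruction}
There is an endomorphism $\Theta$ of $\overline{K}_1(A)$, natural in the $k$-algebra $A$, such that the following hold for each unimodular row $v$ of length $r+1$:
\begin{enumerate}
\item[(i)] If $v$ is completable, then $\tau(v)$ lies in the image of $\Theta$;
\item[(ii)] We have $\Theta(\tau(v))=(-1)^r\,r!\,\tau(v)$.
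\end{enumerate}
\end{lemma}

\begin{proof}
The operations $\lambda^j$ are additive on $K_1$ for $j\geq 1$, and the Adams operations on $K_1$ are $\psi^j=(-1)^{j-1}j\lambda^j$ (see \cite{Sou}). We put $\Theta=\sum_{j=1}^{r+1}\binom{r}{j-1}\lambda^j$. For $\sigma\in\mathrm{GL}_{r+1}(A)$ we have $[\bigwedge^i\sigma]=\sum_{j=1}^i\binom{r+1}{i-j}\lambda^j[\sigma]$, and hence
\[
\sum_{i=0}^{r+1}(-1)^i\bigl[\textstyle\bigwedge^i\sigma\bigr]=(-1)^{r+1}\Theta[\sigma].
\]
If $v$ is the first row of $\sigma$, then the matrices $\bigwedge^i\sigma$ form an isomorphism between the Koszul complexes of $v$ and $e$. Since $\tau(e)=0$, we get $\tau(v)=\pm\Theta[\sigma]$, which proves (i).

It suffices to prove (ii) for the universal row $a$ on the quadric $Q_k$ of Lemma~\ref{lemma:criterion}. By homotopy invariance and localization, $\overline{K}_1(Q_k)\cong K_1(Z_k)/k^\times$ is isomorphic to the group $K_0$ of $\A^{r+1}_k$ with support in the origin. This group is infinite cyclic. The Adams operation $\psi^j$ commutes with the boundary map and acts on this group by $j^{r+1}$ \cite{Sou}. So $\lambda^j$ acts on $\overline{K}_1(Q_k)$ by $(-1)^{j-1}j^r$, and $\Theta$ acts by
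\[
\sum_{\ell=0}^r(-1)^\ell\binom{r}{\ell}(\ell+1)^r=(-1)^r\,r!.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:counterexample}
Let $k$ be a field of characteristic $p$ with $0<p\leq r$, and let $R$ be the local ring of $A_r$ at the origin. Then the row $v(t)=(1+zt,x_1,\ldots,x_r)$ over $R[t]$ is unimodular, but not completable.
\end{prop}

\begin{proof}
The row is unimodular over $A_r[t]$ since $(1+zt)(1-zt)+t^2\sum x_iy_i=1$. By Lemma~\ref{lemma:K1}, the group $\overline{K}_1(A_r)$ is killed by $p$, it is generated by the classes $\tau(v(\lambda))$ for $\lambda\in k$, and $\tau(v(1))\neq 0$. Since $p$ divides $r!$, Lemma~\ref{lemma:obstruction}(ii) shows that $\Theta$ vanishes on $\overline{K}_1(A_r)$. By Lemma~\ref{lemma:obstruction}(i), the row $v(1)$ is not completable over $A_r$.

The row $v(0)$ is completable, so the kernel of $v(t)$ is not extended from $A_r$. By Quillen's Patching Theorem, it fails to be free over $(A_r)_{\mathfrak{m}}[t]$ for some maximal ideal $\mathfrak{m}$. The scheme $\Spec A_r$ is smooth outside the origin, so Lindel's Theorem \cite{Lin} forces $\mathfrak{m}$ to be the origin.
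\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equivalence}]
The implication $(i)\Rightarrow(ii)$ is Theorem~\ref{thm:Suslin}. The implication $(ii)\Rightarrow(iii)$ holds because local rings are Hermite. For $(iii)\Rightarrow(i)$, suppose that $r!$ lies in a maximal ideal of $\Gamma$. The residue field $k$ at this ideal has characteristic $p$ with $0<p\leq r$. The local $\Gamma$-algebra of Proposition~\ref{prop:counterexample} then violates $(iii)$.
\end{proof}

\end{document}
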